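\documentclass{article}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Li}{\operatorname{Li}}

\begin{document}
\title{Finding the relations among the sums of given series\\ at almost all rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

1. Euler's summation formula separates series into two kinds.\footnote{L. Euler, \emph{Inventio summae cuiusque seriei ex dato termino generali} (E47), \S\S20 and 24.} For some it terminates and gives the sum in algebraic form. For others, such as the reciprocal cubes, it leads to new functions and gives only decimal values. It is now usually easy to show that such a function is transcendental. It is much harder to show that its value at a rational point is irrational, or that several values satisfy no relation which the functions do not satisfy.

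For Siegel's $E$-functions this problem is solved: by theorems of Siegel, Shidlovskii and Beukers, every relation among the values at a nonzero, nonsingular algebraic point comes from a relation among the functions.\footnote{F. Beukers, Ann. of Math. \textbf{163} (2006).} Siegel's $G$-functions include the series $\sum x^n/n^k$ and the hypergeometric series, and their differential equations include those of periods. For these, the corresponding theorems of Galochkin, Bombieri, the Chudnovskys and Andr\'e apply at $x=a/q$ only when $q$ exceeds a sufficiently high power of $|a|$.\footnote{A. I. Galochkin, Mat. Sb. \textbf{95} (1974); E. Bombieri, \emph{On $G$-functions} (1981); D. V. and G. V. Chudnovsky, Lecture Notes in Math. \textbf{1135} (1985); Y. Andr\'e, \emph{$G$-functions and Geometry} (1989).} Such points crowd at the origin and have density zero. I shall prove the conclusion, for relations of any bounded degree, at almost all rational points.

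\medskip
2. Let $A$ be a $u\times u$ matrix over $\Q(t)$. Choose a nonzero $T\in\Z[t]$ such that $TA$ has entries in $\Z[t]$, and let $\delta$ bound the degrees of $T$ and of these entries. The solutions of $f'=Af$ satisfy $f^{(k)}=A_kf$, where $T^kA_k$ has entries in $\Z[t]$ of degree at most $k\delta$. The system satisfies \emph{Galochkin's condition} if there are a constant $C$ and positive integers $D_m\le C^m$ such that
\[
D_m\,\frac{T^kA_k}{k!}\quad\text{has entries in }\Z[t]\qquad(0\le k\le m).
\]
Let $J$ be a real interval containing no zero of $T$, and let $f$ be any complex solution on $J$. Call a rational $x\in J$ \emph{exceptional} if some row $c\in\Q^u$ with $cf(x)=0$ is not the value at $x$ of a row $v\in\Q(t)^u$, regular at $x$, with $vf=0$ identically. The height of a reduced fraction $a/q$ is $\max(|a|,q)$.

\medskip
\noindent\textbf{Theorem.} \emph{Suppose that the system satisfies Galochkin's condition, and let $\epsilon>0$. The number of exceptional points of height at most $H$ is
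\[
O\bigl(H^{2-2/u+\epsilon}\bigr).
\]
The number of them with any one prescribed denominator is $O(H^{1-1/u+\epsilon})$. The constants depend only on $A$ and $\epsilon$.}

\medskip
An interval contains $\asymp H^2$ rationals of height at most $H$, so the exceptions have density zero. No bound is imposed on the coefficients of the relation, and no condition on the initial values of $f$.

\medskip
3. Several consequences are drawn below.
\begin{itemize}
\item The numbers $1,\Li_1(x),\dots,\Li_s(x)$ are linearly independent over $\Q$ for almost all rational $x<1$ (\S12).
\item A transcendental $G$-function with rational coefficients is irrational at almost all rational points (\S13).
\item In a one-parameter family of varieties over $\Q$, the relations of bounded degree among the periods of almost every rational fibre come from the family (\S13).
\item The canonical height of $(0,0)$ on $y^2+y=x^3+ax$ is irrational for almost all positive integers $a$ (\S\S14--15).
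\end{itemize}
In \S\S16--18 I prove the corresponding theorem for the sums $\sum_{n\ge0}(n+x)^{-k}$, which are Euler's own summatory functions for the reciprocal powers, up to sign, shift and a constant.

The method has two limits. It decides no individual point. It also does not prove transcendence, because the saving in the exponent decreases as the degree of the relation grows.

\medskip
4. Earlier work away from the origin is of a different kind. Fischler and Rivoal, and recently Mistiaen, bound from below the dimension spanned by a long list of values at one point.\footnote{S. Fischler and T. Rivoal, J. Eur. Math. Soc. \textbf{22} (2020); L. Mistiaen, arXiv:2610.09774.} Calegari, Dimitrov and Tang, Fauzan, and Lai treat particular constants.\footnote{F. Calegari, V. Dimitrov and Y. Tang, arXiv:2408.15403; A. Fauzan, \emph{$\zeta(5)$ is irrational}, Zenodo (2026); L. Lai, arXiv:2610.06838.} The counting theorems of Bombieri and Pila and of Masser require a bound for the height of the value as well as of the argument.\footnote{E. Bombieri and J. Pila, Duke Math. J. \textbf{59} (1989); D. Masser, J. Number Theory \textbf{131} (2011).}

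The proof combines three known ideas. The use of a determinant to show that special points cannot cluster in a short interval goes back to D\"orge's proof of Hilbert's irreducibility theorem,\footnote{K. D\"orge, Math. Ann. \textbf{96} (1927).} and to Bombieri and Pila. The operator $d/dt-A$ is applied to polynomial vectors as in the work of the Chudnovskys. The nonvanishing is a form of Shidlovskii's lemma at several points, as in the work of Bertrand and Beukers.\footnote{D. Bertrand and F. Beukers, Ann. Sci. \'Ec. Norm. Sup. \textbf{18} (1985).}

What is added is the following observation. A relation at a single point can be continued by the differential equation to a relation with power series coefficients. Taking more and more of these coefficients makes the unknown size of the original relation irrelevant. Moreover, the continuations from all exceptional points annihilate the same solution $f$, so they span a space one dimension smaller than expected. This loss of one dimension gives the saving in the exponent.

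\medskip
5. Let $x_1,\dots,x_n$ be distinct exceptional points of height at most $H$, where $n,H\ge2$. Let $q_i$ be the denominator of $x_i$. Suppose that $t_0\in J$, that the disc $|t-t_0|<2R$ contains no zero of $T$, and that
\[
|x_i-t_0|\le\lambda R,\qquad 0<\lambda\le\tfrac14 .
\]
For each $i$ choose an integer row which shows that $x_i$ is exceptional. Continue it to a row $c_i(t)$ of holomorphic functions on the disc by the equation $c_i'=-c_iA$. For every column $g$ we then have
\[
(c_ig)'=c_i\,\partial g,\qquad\text{where }\partial g=g'-Ag .
\]
In particular $c_if=0$ throughout the disc.

Expanding an arbitrary solution about $t$ and evaluating at $x_i$, we find that near $x_i$
\[
c_i(t)=c_i(x_i)\sum_{k\ge0}\frac{(x_i-t)^k}{k!}A_k(t).
\]
Put $t=x_i+s$. The polynomial $q_i^\delta T(x_i+s)$ lies in $\Z[s]$, and its constant term $\tau_i$ is not zero. For $k\le m$, the matrix $q_i^{k\delta}D_mT^kA_k/k!$ also has entries in $\Z[s]$. Hence the first $m$ Taylor coefficients of $c_i$ at $x_i$ are rational, with the common denominator
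\begin{equation}\label{den}
D_m|\tau_i|^m\le(C_1H^\delta)^m ,
\end{equation}
where $C_1$ depends only on $A$.

\medskip
6. For a nonempty set $I\subset\{1,\dots,n\}$, let $\mathcal N_I$ be the space of columns $g\in\Q(t)^u$ such that $c_ig=0$ identically for all $i\in I$. This space is stable under $\partial$. Let $\rho(I)\ge1$ be its codimension. Choose $I$ so that $|I|/\rho(I)$ is as large as possible, and write $\mathcal N=\mathcal N_I$ and $\rho=\rho(I)$. Comparison with the full set gives
\begin{equation}\label{ratio}
|I|/\rho\ge n/u .
\end{equation}

I claim that \emph{the rows $c_i(t)$ with $i\in I$ span a complex vector space of dimension at most $\rho-1$}. In particular $\rho\ge2$.

Let $\mathcal V\subset\Q(t)^u$ be the space of rows annihilating $\mathcal N$; it has dimension $\rho$. Fix $i\in I$. Choose a basis of $\mathcal V$ which is regular at $x_i$ and has independent values there. The row $c_i(t)$ is a combination of this basis with coefficients in $\Q[[t-x_i]]$. So $c_i(x_i)$ is the value of an element of $\mathcal V$ regular at $x_i$. Since $x_i$ is exceptional, $\mathcal V$ does not annihilate $f$.

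Now extend scalars to the field of meromorphic functions on the disc. The elements of $\mathcal V$ which annihilate $f$ form a space of dimension $\rho-1$, and this space contains all $c_i$ with $i\in I$. Solutions of $c'=-cA$ which are independent over $\C$ have independent values at every point, so they are independent over this field. The claim follows.

\medskip
7. Choose $\rho$ coordinate vectors $e_j$ which span a complement of $\mathcal N$. For a large integer $m$, consider the following matrix.
\begin{itemize}
\item The columns are indexed by the $\rho L$ vectors $g=t^le_j$, with $0\le l<L$.
\item The rows are indexed by the pairs $(i,k)$, with $i\in I$ and $0\le k<m$.
\item The entry is the $k$th Taylor coefficient of $c_ig$ at $x_i$.
\end{itemize}
I shall show that \emph{the columns are independent for some $L=|I|m/\rho-O(1)$}. Here and in \S\S8--9, the points and the rows $c_i$ are fixed, $m$ tends to infinity, and implied constants may depend on everything except $m$.

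Suppose that $g\ne0$ is a rational combination of the vectors $t^le_j$, and that $c_ig$ vanishes to order at least $m$ at $x_i$ for every $i\in I$. Then $g\notin\math{N}$. Let $\mathcal U$ be the space spanned over $\Q(t)$ by $\mathcal N$ and all the $\partial^kg$. It is stable under $\partial$. Put $\nu=\dim\mathcal U/\mathcal N$. The vectors $g,\partial g,\dots,\partial^{\nu-1}g$ form a basis of $\mathcal U/\mathcal N$. Fix a basis $n_1,\dots,n_{u-\rho}$ of $\mathcal N$ with polynomial entries, independently of $m$. Then
\[
w=n_1\wedge\dots\wedge n_{u-\rho}\wedge g\wedge T\partial g\wedge\dots\wedge T^{\nu-1}\partial^{\nu-1}g
\]
is not zero, and its coordinates are polynomials of degree at most $\nu L+O(1)$.

Let $I_0$ be the set of $i\in I$ for which $c_i$ annihilates $\mathcal U$. If $I_0$ is not empty, then $\rho(I_0)\le\rho-\nu$. The choice of $I$ therefore gives $|I_0|\le|I|(\rho-\nu)/\rho$. So at least $|I|\nu/\rho$ elements of $I$ lie outside $I_0$.

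For such an $i$, take a polynomial vector $h\in\mathcal U$ with $c_ih\ne0$. Applying a suitable power of $\partial$, we may replace it by a vector $h\in\mathcal U$, regular at $x_i$, for which $c_ih$ does not vanish at $x_i$. Write each factor $p$ of $w$ as
\[
p=\tilde p+\frac{c_ip}{c_ih}\,h,\qquad c_i\tilde p=0 .
\]
Over $\Q((t-x_i))$, the vectors $\tilde p$ lie in a hyperplane of $\mathcal U$, so their exterior product is zero. Each $c_ip$ vanishes to order at least $m-u$ at $x_i$, because $c_i\partial^kg=(c_ig)^{(k)}$. Hence $w$ vanishes to that order at $x_i$.

Counting the zeros of a nonzero coordinate of $w$, we obtain
\[
\frac{|I|\nu}{\rho}(m-u)\le\nu L+O(1).
\]
This is impossible when $L=\lfloor|I|m/\rho\rfloor-C_2$ with a large enough constant $C_2$. We fix this value of $L$.

\medskip
8. Put $N=\rho L$. By \S7 we can choose $N$ rows with determinant $\Delta\ne0$. Put $\Theta=q$ if all the $x_i$ have the same denominator $q$. Alternatively, put $\Theta=Q^2$ if all their denominators are at most $Q$.

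By \eqref{den}, the entry in row $(i,k)$ and column $t^le_j$ becomes an integer when multiplied by $q_i^lD_m\tau_i^m$. In the first case we clear the powers $q^l$ by columns. In the second we multiply each row by $q_i^L$. In both cases
\begin{equation}\label{lower}
|\Delta|\ge\Theta^{-NL/2}\,(C_1H^\delta)^{-mN}.
\end{equation}

\medskip
9. To bound $\Delta$ from above, replace $t^l$ by $(t-t_0)^l$, which does not change the determinant. By \S6, the $c_i$ with $i\in I$ are constant combinations of $\rho-1$ holomorphic rows $b_1,\dots,b_{\rho-1}$. Expand
\[
b_\alpha(t)\,(t-t_0)^le_j=R^l\sum_{h\ge0}\beta_{\alpha h,\,jl}\Bigl(\frac{t-t_0}{R}\Bigr)^h .
\]
Cauchy's inequality on $|t-t_0|=R$ gives $\beta_{\alpha h,\,jl}=O(1)$. The $k$th Taylor coefficient of $((t-t_0)/R)^h$ at $x_i$ has absolute value at most
\[
\binom hk(\lambda R)^{h-k}R^{-h}\le(2\lambda)^h(\lambda R)^{-k}\le(2\lambda)^h(2H^2)^m .
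\]
The last step uses $2\lambda R\ge|x_1-x_2|\ge H^{-2}$.

The Cauchy--Binet formula now expresses $\Delta$ as a sum over sets of $N$ distinct pairs $(\alpha,h)$. There are only $\rho-1$ values of $\alpha$, so in each set
\[
\sum h\ge\frac{N^2}{2(\rho-1)}-O(N).
\]
Since $2\lambda\le\frac12$, the sum of $(2\lambda)^{\sum h}$ over all these sets exceeds its largest term by a factor at most $e^{O(N)}$. Consequently
\begin{equation}\label{upper}
|\Delta|\le e^{O(N\log N)}\,R^{NL/2}\,(2H^2)^{mN}\,(2\lambda)^{N^2/(2\rho-2)} .
\end{equation}

\medskip
10. Compare \eqref{lower} with \eqref{upper}, raise both to the power $2/(NL)$, and let $m\to\infty$. Since $m/L\to\rho/|I|$, we get
\[
(2\lambda)^{-\rho/(\rho-1)}\le\Theta R\,\bigl(2C_1H^{\delta+2}\bigr)^{2\rho/|I|}.
\]
All constants depending on the chosen relations have disappeared. Use \eqref{ratio} and $\rho\le u$, and choose $n$ large in terms of $A$ and $\epsilon$ alone. Then
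\begin{equation}\label{gap}
(2\lambda)^{-u/(u-1)}\le\Theta R\,H^\epsilon .
\end{equation}
Thus $n$ exceptional points cannot lie too close together. If $u=1$, then \S6 shows that there are no exceptional points at all.

It remains to count. A rational $x\in J$ of height at most $H$ satisfies $|x|\le H$ and $|T(x)|\ge H^{-\delta}$. So its distance from the zeros of $T$ is $\gg H^{-\delta}$. By dyadic subdivision, we can cover these rationals by $O(\log H)$ subintervals of $J$ with the following property. If $R$ is the length of a subinterval, then each of its points $x$ satisfies $R\le\max(1,|x|)$ and has distance at least $2R$ from the zeros of $T$.

On such a subinterval, the denominators are at most $H/\max(1,R)$. Hence $\Theta R\le H^\kappa$, where $\kappa=1$ if the denominator is prescribed and $\kappa=2$ otherwise. Take
\[
\lambda=\tfrac14H^{-(\kappa+\epsilon)(1-1/u)} .
\]
Then \eqref{gap} fails, so every piece of length $2\lambda R$ contains fewer than $n$ of the points being counted. There are $O(\lambda^{-1}\log H)$ pieces in all. This proves the theorem.

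\medskip
11. For the applications we need to enlarge systems without losing Galochkin's condition. The matrix series $\sum A_ks^k/k!$ carries a solution from $t$ to $t+s$. Direct sums, tensor products and symmetric powers of systems correspond to the same operations on this series, so they preserve the condition.

We may also adjoin a function $F$ with $F'=vf$, where $v\in\Q(t)^u$. Its $k$th Taylor coefficient is $1/k$ times the $(k-1)$st coefficient of $vf$. So it suffices to enlarge $T$ and to multiply $D_m$ by $\operatorname{lcm}(1,\dots,m)\le3^m$.

Call a function \emph{arithmetic} if it is a $\Q(t)$-linear combination of the components of a solution of such a system. We cut the interval at the finitely many singularities when necessary. The arithmetic functions form a ring which contains the complex constants and is closed under differentiation and integration.

\medskip
\noindent\textbf{Corollary.} \emph{(a) Fix $d\ge1$ and put $U=\binom{u+d}{d}$. For all but $O(H^{2-2/U+\epsilon})$ rational $x\in J$ of height at most $H$, every polynomial relation over $\Q$ of degree at most $d$ among the components of $f(x)$ is the specialization of a relation over $\Q(t)$ among the components of $f$.}

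\emph{(b) Suppose that finitely many arithmetic functions are linearly independent over $\Q(t)$. Then there is $\theta>0$ such that their values are linearly independent over $\Q$ at all but $O(H^{2-2\theta})$ rationals, and all but $O(H^{1-\theta})$ integers, of height at most $H$ in their interval of definition.}

\medskip
For (a), apply the theorem to the column of monomials of degree at most $d$.

For (b), write the functions as $v_1f,\dots,v_sf$ for a single system. Append to $v_1,\dots,v_s$ a basis of the rational rows annihilating $f$. The resulting rows are independent over $\Q(t)$, so their values are defined and independent at all but finitely many $x$. At such an $x$, no nontrivial combination of $v_1(x),\dots,v_s(x)$ is the value of a row annihilating $f$. A relation among the values of the functions therefore makes $x$ exceptional.

\medskip
12. I turn to examples. For $f=(1,\sqrt t)$, the exceptional points are the squares of rationals. Both exponents in the theorem are therefore best possible when $u=2$.

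Next take
\[
\Li_k(x)=x+\frac{x^2}{2^k}+\frac{x^3}{3^k}+\cdots,
\]
continued analytically to $x<1$. The column $(1,\Li_1,\dots,\Li_s)$ is built by successive integrations, and the functions $\Li_k$ are known to be algebraically independent over $\C(t)$. So $1,\Li_1(x),\dots,\Li_s(x)$ are linearly independent over $\Q$ for all but
\[
O\bigl(H^{2-2/(s+1)+\epsilon}\bigr)
\]
rationals $x<1$ of height at most $H$. In particular, $\Li_2(x)$ is irrational with at most $O(H^{4/3+\epsilon})$ exceptions.

By part (a) of the corollary, polynomial relations of any fixed degree among these values are also excluded at almost all points. The same holds for $\log x$ and $\log(1+x)$ with $x>0$. For example, their product is irrational for almost all positive rational $x$.

\medskip
13. Two published theorems supply many more systems.\footnote{Andr\'e, \emph{op. cit.}, Chapter VI for the first and the Appendix to Chapter V for the second.}

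The first, due to the Chudnovskys, says that the minimal differential equation of a $G$-function satisfies Galochkin's condition. If a $G$-function $F$ with rational coefficients is transcendental, we apply part (b) to $1,F,\dots,F^d$. At almost all rational points of the interval of convergence, $F(x)$ is then not an algebraic number of degree at most $d$. This covers every series $\sum a_nx^n$ with rational terms whose sum is not an algebraic function, and for which $a_{n+1}/a_n$ is a rational function of $n$ with rational zeros and poles and a finite nonzero limit.

The second, due to Andr\'e, says that the Picard--Fuchs system of a smooth proper family over an open part of the line, defined over $\Q$, satisfies Galochkin's condition. Take the direct sum of one copy of this system for each cycle in a basis, and let $f$ consist of all the periods. Part (a) shows that, for almost all rational $x$, every relation of degree at most $d$ over $\Q$ among the periods of the fibre at $x$ is inherited from the family.

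\medskip
14. A less immediate example is the canonical height. Silverman has asked whether it is irrational for nontorsion points on elliptic curves over $\Q$, and I know of no case in which this had been proved. Consider
\[
E_t:\ y^2+y=x^3+tx,\qquad P=(0,0),\qquad t>0 .
\]
\emph{For each $d$ there is $\theta>0$ such that, for all but $O(H^{1-\theta})$ positive integers $a\le H$, the canonical height of $P$ on $E_a$ is not an algebraic number of degree at most $d$.}

The Weierstrass invariants are $g_2=-4t$ and $g_3=-1$, and the real locus is connected. Let $\sigma$, $Z=\sigma_z/\sigma$ and $\wp$ be the Weierstrass functions. Let $\omega$ be the real period and $\eta$ its quasi-period. Let $z\in(0,\omega)$ be the parameter of $P$, so that $\wp(z)=0$ and $\wp'(z)=1$.

When $t$ is an integer, $P$ is an integral point with nonsingular reduction at every prime. With $\mathcal D=-64t^3-27$, its local heights at the primes therefore add up to $\frac1{12}\log|\mathcal D|$. Its archimedean local height is $-\log|e^{-\eta z^2/(2\omega)}\sigma(z)\mathcal D^{1/12}|$.\footnote{J. H. Silverman, \emph{Advanced Topics in the Arithmetic of Elliptic Curves}, Theorems VI.2.1, VI.3.2 and VI.4.1.} So the canonical height is the value at $t$ of the function
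\[
\mathfrak h(t)=\frac{\eta z^2}{2\omega}-\log\sigma(z).
\]
Rescale the lattice by $t^{1/4}$. As $t\to\infty$, the invariants tend to $(-4,0)$, and $P$ tends to a point of order two. Hence $\mathfrak h(t)=\frac14\log t+O(1)$, and $\mathfrak h$ is not an algebraic function.

\medskip
15. It remains to show that $\omega$ and $\omega\mathfrak h$ are arithmetic. We use Weierstrass's two equations
\[
z\sigma_z-4g_2\sigma_{g_2}-6g_3\sigma_{g_3}=\sigma,\qquad
\sigma_{zz}=12g_3\sigma_{g_2}+\tfrac23g_2^2\sigma_{g_3}-\tfrac1{12}g_2z^2\sigma .
\]
Eliminating $\sigma_{g_3}$ gives, at fixed $z$,
\begin{equation}\label{sigma}
\partial_t\log\sigma=\alpha\Bigl(Z^2-\wp+\frac{g_2z^2}{12}\Bigr)+\beta\,(zZ-1),\qquad\alpha,\beta\in\Q(t).
\end{equation}
Differentiating once and twice in $z$ gives $\partial_tZ$ and $\partial_t\wp$. Along the point $P$, where $\wp=0$ and $\wp'=1$, it follows that
\[
\frac{dz}{dt}=-\beta z-2\alpha Z+r_1,\qquad
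\frac{dZ}{dt}=\frac{\alpha g_2}{6}z+\beta Z+r_2,\qquad r_1,r_2\in\Q(t).
\]
These equations remain true when a period is added to $z$. So the homogeneous system is the Picard--Fuchs system of the periods and quasi-periods, and these are arithmetic by \S13. Its fundamental matrix has constant determinant. Variation of constants therefore shows that $z$ and $Z(z)$ are arithmetic.

By \eqref{sigma}, the total derivative of $\log\sigma(z)$ is arithmetic, and hence so is $\log\sigma(z)$. Thus $\omega\mathfrak h=\frac12\eta z^2-\omega\log\sigma(z)$ is arithmetic.

The functions $\omega^d\mathfrak h^j$ with $0\le j\le d$ are now arithmetic and linearly independent over $\Q(t)$. Part (b) of the corollary gives the assertion of \S14.

\medskip
16. Finally I come back to the series treated by Euler, in which the variable enters the general term by translation:
\[
\zeta(k,x)=\frac1{x^k}+\frac1{(x+1)^k}+\frac1{(x+2)^k}+\cdots .
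\]
Lai and Li proved that, for fixed $k\ge2$, the numbers $\zeta(k,a/q)$ with $1\le a<q$ span a space of dimension $\gg\log q$.\footnote{L. Lai and J. Li, arXiv:2505.12687.} These functions satisfy no algebraic differential equation, but their difference equation can take its place.

\medskip
\noindent\textbf{Theorem.} \emph{Fix $s\ge2$, $d\ge1$ and $\epsilon>0$, and put $u=\binom{s-1+d}{d}$. For all but $O(q^{1-1/u+\epsilon})$ integers $a$ with $1\le a<q$, the numbers
\[
\zeta(2,a/q),\ \zeta(3,a/q),\ \dots,\ \zeta(s,a/q)
\]
satisfy no nonzero polynomial relation over $\Q$ of degree at most $d$.}

\medskip
Write $\xi(t)=(\zeta(2,t),\dots,\zeta(s,t))$, and let $f$ be the column of its $u$ monomials of degree at most $d$. Suppose that $F_i(\xi(x_i))=0$ at $n$ distinct points $x_i=a_i/q$ in $(0,1)$, where the $F_i$ are nonzero integer polynomials of degree at most $d$. We may assume that $q$ is large and $n\ge q^{1/2}$.

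Let $c_i(t)$ be the row of coefficients of the polynomial
\[
y\longmapsto F_i\bigl(y+\xi(x_i)-\xi(t)\bigr).
\]
Then $c_if=0$. Since $\zeta(k,t)-\zeta(k,t+1)=t^{-k}$, the rows $c_i(x_i+k)$ are rational for all integers $k\ge0$. Also $c_i(t+1)=c_i(t)B(t)$, where $B$ is a unipotent matrix over $\Z[1/t]$ which does not depend on $i$. Put $\partial g(t)=B(t)g(t+1)$, so that
\[
(c_i\,\partial g)(t)=(c_ig)(t+1).
\]

Define $\mathcal N$, $\mathcal V$, $I$ and $\rho$ as in \S6. By H\"older's theorem on the gamma function, the components of $f$ are independent over $\C(t)$. So $\mathcal V$ does not annihilate $f$. Moreover, $c_i(t)$ is the constant row $c_i(1)$ multiplied by an invertible meromorphic matrix independent of $i$. The argument of \S6 therefore shows again that the $c_i$ with $i\in I$ span at most $\rho-1$ complex dimensions.

\medskip
17. Form the matrix with columns $g=\binom tl e_j$ for $0\le l<L$, and with entries $(c_ig)(x_i+k)$ for $i\in I$ and $0\le k<m$. Suppose that a nonzero combination $g$ of the columns gives zero in every row. Define $\mathcal U$, $\nu$, $I_0$ and $w$ as in \S7, except that the factors $T^k$ are omitted and denominators are cleared by fixed powers of $t,t+1,\dots,t+u$. The coordinates of $w$ again have degree at most $\nu L+O(1)$.

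Let $i\in I\setminus I_0$ and $x=x_i+k$, where $0\le k<m-u$. Choose a polynomial vector $h\in\mathcal U$ with $c_ih\ne0$. This function is holomorphic and of polynomial growth in $\operatorname{Re}t\ge1$. By Blaschke's condition it cannot vanish at all the points $x+1,x+2,\dots$. So for some $k'$, the function $c_i\partial^{k'}h$ is not zero at $x$.

Thus $c_i(x)$ does not annihilate the fibre of $\mathcal U$ at $x$. It does annihilate the values at $x$ of all the factors of $w$. Hence $w(x)=0$. We have found at least $(m-u)|I|\nu/\rho$ zeros of $w$. As in \S7, the columns are therefore independent for some $L=|I|m/\rho-O(1)$. Let $\Delta\ne0$ be a minor of order $N=\rho L$.

\medskip
18. For $x\in q^{-1}\Z$, the denominator of $\binom xl$ divides $q^l\prod_{p\mid q}p^{\lfloor l/(p-1)\rfloor}$. This number divides $q^{2l}$, and it is $O(q^{1+\epsilon})^l$. For $0<x<1$ and $0\le k<m$ we also have the identity
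\[
\frac{1}{x+k}\binom{x+m-1}{m}
=\binom{x+k-1}{k}\binom{x+m-1}{m-1-k}\Big/\Bigl(m\binom{m-1}{k}\Bigr),
\]
and $m\binom{m-1}{k}$ divides $\operatorname{lcm}(1,\dots,m)$. So the numbers $1/(x_i+k)$ with $k<m$ have the common denominator
\[
q^{2m}\operatorname{lcm}(1,\dots,m)\binom{x_i+m-1}{m}\le(3q^2)^m .
\]
It follows that
\[
|\Delta|\ge(C_3q^{1+\epsilon})^{-NL/2}\,(3q^2)^{-sdmN},
\]
where $C_3$ depends only on $\epsilon$.

For the upper bound, multiply each row by $\sin^{sd}(\pi x_i)$, up to sign. This changes $\Delta$ by a factor $e^{O(N)}$. Let $b_1,\dots,b_{\rho-1}$ span the $c_i$ with $i\in I$. The functions
\[
\sin^{sd}(\pi t)\,b_\alpha(t)\binom tl e_j
\]
are entire. On $|t|=L$ they are $O(e^{C_4L})$, where $C_4$ depends only on $s$ and $d$. Expand them in powers of $t/L$. All the points $x_i+k$ lie in $(0,m)$, and $m/L\to\rho/|I|\le u/n<\frac12$. The Cauchy--Binet argument of \S9 gives
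\[
|\Delta|\le e^{C_4NL+O(N\log N)}\,(m/L)^{N^2/(2\rho-2)} .
\]
Comparing the two bounds and letting $m\to\infty$, we obtain
\[
(n/u)^{u/(u-1)}\le C_3e^{2C_4}\,q^{1+\epsilon}\,(3q^2)^{2sdu/n}.
\]
The last factor is bounded, because $n\ge q^{1/2}$. Hence $n=O(q^{1-1/u+\epsilon})$, as asserted. In particular, taking $d=1$, the numbers $1,\zeta(2,a/q),\dots,\zeta(s,a/q)$ are linearly independent over $\Q$ for all but $O(q^{1-1/s+\epsilon})$ of the numerators $a$.

\end{document}
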